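\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\bS{\mathbb S}\def\p{\partial}\def\na{\nabla}
\def\al{\alpha}\def\la{\lambda}\def\La{\Lambda}\def\vp{\varphi}\def\ve{\varepsilon}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cL{\mathcal L}
\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cV{\mathcal V}\def\cX{\mathcal X}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\wind}{wind}
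\begin{document}

\title{\bf\normalsize NON-SOLVABILITY OF LERAY'S PROBLEM AT LARGE FLUX IN A PIPE WITH THE NAVIER-SLIP OR NO-SLIP BOUNDARY CONDITION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Leray's problem asks for a steady Navier--Stokes flow of given flux through a distorted pipe that tends to the Poiseuille flows of the two outlets. It is solvable when the flux is small. We prove that in three dimensions a restriction on the flux is necessary. For every friction coefficient $\al\in(0,\infty]$ and every flux $\Phi$ such that $\al\Phi$ exceeds an absolute constant, there is a smooth pipe in which the problem has no solution. This includes the classical no-slip case $\al=\infty$. The downstream cross section is a disc with finitely many holes.

First, we construct a cross section whose Poiseuille flow has additional steady modes that grow downstream. Second, we deduce that the linearization at any solution has negative Fredholm index. Third, we show that a generic deformation of the wall then leaves no solution. As a consequence, some straight pipes with no-slip walls carry bounded steady flows other than the Poiseuille flow.
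\end{abstract}

\tableofcontents

\section{Introduction}
We study the stationary Navier--Stokes equations
\begin{equation}\label{NS}
u\cdot\na u+\na p-\Delta u=0,\qquad \dv u=0\qquad\text{in }\cD\subset\R^3.
\end{equation}
Points are written $(x_h,z)$ with $x_h\in\R^2$. The domain $\cD$ is a \emph{pipe}: it is connected and $C^\infty$, its part in $\{|z|\le Z\}$ is bounded, and the rest consists of two outlets
\[
\cD_L=\Sigma_L\times(-\infty,-Z),\qquad \cD_R=\Sigma_R\times(Z,\infty),
\]
where $\Sigma_L,\Sigma_R\subset\R^2$ are smooth bounded domains. On the wall we impose the Navier-slip condition
\begin{equation}\label{BC}
2(\bS u\,n)_{\tan}+\al u_{\tan}=0,\qquad u\cdot n=0\qquad\text{on }\p\cD .
\end{equation}
Here $\bS u$ is the symmetric part of $\na u$, $n$ is the outer normal and $0<\al\le\infty$. For $\al=\infty$, \eqref{BC} means $u=0$, and all boundary integrals in weak formulations are omitted.

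We split velocities as $u=(v,w)$ and test fields as $\vp=(\psi,\vp_3)$, with $v,\psi$ horizontal. We put $\Omega_\zeta=\cD\cap\{\zeta<z<\zeta+1\}$. The space $\cV$ consists of the solenoidal fields in $H^1(\cD)$ that are tangent to the wall, or vanish there if $\al=\infty$. Such fields have zero flux.

\subsection{Leray's problem}
For $i=L,R$, the Poiseuille flow of flux $\Phi>0$ is $g^ie_3$, where
\[
-\Delta_hg^i=\text{const}\ \text{ in }\Sigma_i,\qquad \p_ng^i+\al g^i=0\ \text{ on }\p\Sigma_i,\qquad \int_{\Sigma_i}g^i=\Phi .
\]

\begin{definition}\label{def}
A field $u\in H^1_{\rm loc}(\overline\cD)$ solves Leray's problem with flux $\Phi$ if
\begin{itemize}
\item[(i)] $u$ is solenoidal, is tangent to $\p\cD$ (zero on $\p\cD$ if $\al=\infty$), and has flux $\Phi$;
\item[(ii)] for all $\vp\in\cV$ of bounded support, or equivalently all smooth such $\vp$,
\begin{equation}\label{weak}
2\int_\cD\bS u:\bS\vp+\al\int_{\p\cD}u\cdot\vp+\int_\cD(u\cdot\na u)\cdot\vp=0;
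\end{equation}
\item[(iii)] $\|u-g^Le_3\|_{H^1(\Omega_{-\zeta})}+\|u-g^Re_3\|_{H^1(\Omega_\zeta)}\to0$ as $\zeta\to+\infty$.
\end{itemize}
\end{definition}

Condition (iii) is weaker than the usual requirement $u-g^ie_3\in H^1(\cD_i)$. Li, Pan and Yang \cite{LPY} proved that for $0<\al<\infty$, in any pipe that contains a straight pipe, a solution exists when $\Phi\le\Phi_0(\al,\cD)$. For $\al=\infty$ the small-flux result is due to Amick \cite{Am}. The question left open is whether a solution exists for every flux.

\subsection{Main results}
Our first theorem answers this question in the negative.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. If $0<\al\le\infty$, $\Phi>0$ and $\al\Phi\ge C_0$, then there is a pipe $\cD$ in which Leray's problem with flux $\Phi$ has no solution. The section $\Sigma_L$ is a disc, $\Sigma_R$ is a disc with finitely many disjoint closed discs removed, and $\cD$ contains a straight pipe.
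\end{theorem}

In particular, under the no-slip condition every flux $\Phi>0$ fails in some pipe. The failure is generic once the outlets are chosen. Let $\cD_0$ be a pipe whose wall has a flat piece in $\{|z|<Z\}$. Near that piece, write $\cD_0=\{y>0\}$ in Cartesian coordinates $(x',y)$, and fix a small open disc $D$ in the flat piece. Let $X$ be the Fr\'echet space of $C^\infty$ functions $t(x')$ supported in $\overline D$, and let $X_1$ be a small $C^2$-ball about $0$ in $X$. For $t\in X_1$, let $\cD_t$ be the pipe obtained by moving the wall to $y=t(x')$.

\begin{theorem}\label{generic}
There are sections $\Sigma_L,\Sigma_R$ as in Theorem \ref{main} and a flux $\Phi_*>0$ such that the following holds. For every $\cD_0$ as above with these outlets there is $\al_*<\infty$ such that, for each $\al\in[\al_*,\infty]$, Leray's problem with flux $\Phi_*$ is solvable in $\cD_t$ only for a meagre set of $t\in X_1$.
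\end{theorem}

\begin{corollary}\label{cor}
Let $\al=\infty$ and $\Phi>0$. There is a smooth bounded domain $\Sigma\subset\R^2$ such that \eqref{NS}--\eqref{BC} has a smooth bounded solution in $\Sigma\times\R$ with flux $\Phi$ that is not the Poiseuille flow.
\end{corollary}

\begin{remark}
The holes in $\Sigma_R$ are essential to our construction. Some formulations of Leray's problem admit only simply connected sections. We do not decide that case, nor the planar problem. The pipe in Theorem \ref{main} depends on $\al$ and $\Phi$, and $C_0$ is not explicit.
\end{remark}

\subsection{Main difficulties, strategies and outline of the proof}
\subsubsection*{Difficulties}
\begin{itemize}
\item[(i)] All solutions must be excluded, at a Reynolds number where energy estimates give no control.
\item[(ii)] The linearized problem in the outlet must be understood at all axial frequencies, in spite of the boundary layer at the wall.
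\item[(iii)] Moving the wall yields only one scalar identity between a solution and an adjoint solution. It does not obviously force either to vanish.
\end{itemize}

\subsubsection*{Strategies}
\begin{itemize}
\item[(i)] We compute a Fredholm index. It depends only on the outlets, so it is the same at every solution. If it is negative, a dimension count excludes solutions for generic walls.
\item[(ii)] We first work in a porous medium filling the plane, where there is no wall. At large Reynolds number the index is minus the number of zeros of an analytic function, so one growing mode makes it negative. We produce that mode with concentric rings of asymmetric profile. Only then do we replace the porous medium by a perforated disc.
\item[(iii)] We show by a blow-up argument that the scalar identity cannot survive a rapid oscillation of the wall.
\end{itemize}

\subsubsection*{Outline of the proof}
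Section \ref{S2} collects the tools. Section \ref{S3} constructs $\Sigma_R$, and Section \ref{S4} computes the index. Section \ref{S5} treats deformations of the wall and proves the main results.

\subsection{Related works}
For $\al=\infty$, Ladyzhenskaya and Solonnikov \cite{LS} obtained, for every flux, a solution that is bounded in $H^1(\Omega_\zeta)$ uniformly in $\zeta$. They proved convergence to the Poiseuille flows only for small flux; see also \cite[Chapter XIII]{Ga}. Galdi, Gazzola, Korobkov, Ren and Sperone \cite{GGKRS} showed that in a planar channel the linearization at the Poiseuille flow is invertible for every flux. They recall the question of whether other bounded solutions exist at large flux. Corollary \ref{cor} answers its three-dimensional version for suitable sections. In a circular pipe, Sha, Wang and Xie \cite{SWX2} proved that bounded axisymmetric solutions without backflow are Poiseuille flows.

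For Navier slip, planar channels are treated in \cite{LPY2,SWX1}, and axisymmetric stability in \cite{WX}. In straight pipes, Li, Liu and Zhou \cite{LLZ} found a uniqueness threshold independent of $\al$. Li and Wu \cite{LW} improved it to $\Phi\le c_\Sigma(1+\al)/\al$ for simply connected sections. Thus the product $\al\Phi$ of Theorem \ref{main} also appears in the best uniqueness criterion. We know of no earlier non-existence result for Leray's problem.

Several of our tools are classical. The drag produced by small holes is due to Cioranescu and Murat \cite{CM} and, for Stokes flow, to Allaire \cite{Al}. We prove the variant that we need. The dimension count is a Lipschitz form of the argument of Smale \cite{Sm}. Rapidly oscillating boundary variations go back to Henry \cite{He}, and related variations were used for the Stokes spectrum in \cite{CKL}.

\section{Preliminary}\label{S2}
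\subsection{Reformulation of the dissipation and a cut-off operator}
For solenoidal fields tangent to the wall, integration by parts gives
\begin{equation}\label{E}
E(u,\vp):=2\int_\cD\bS u:\bS\vp+\al\int_{\p\cD}u\cdot\vp=\int_\cD\na u:\na\vp+\int_{\p\cD}\big(\al u\cdot\vp-u\cdot(\vp\cdot\na)n\big).
\end{equation}
We always assume that $\al\ge1$ and that $\al$ is at least twice the modulus of every principal curvature of the wall. Then $E$ is coercive on $\cV$. In an outlet, the contribution of a section $\Sigma$ to \eqref{E} is $\int_\Sigma\p_zu\cdot\p_z\vp$ plus
\begin{equation}\label{Esec}
\cE(u,\vp)=\int_\Sigma\na_hu:\na_h\vp+\int_{\p\Sigma}(\al u\cdot\vp-\kappa\,v\cdot\psi),
\end{equation}
where $\kappa$ is the curvature of $\p\Sigma$.

Let $\cB$ be a bounded right inverse of the divergence, from the mean-zero functions in $L^2(\Sigma)$ to $H^1_0(\Sigma)^2$ \cite[Chapter III]{Ga}. Let $u$ be locally in $\cV$, with zero flux. If $\omega(z)$ is smooth and $\omega'$ is supported in the outlets, set
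\[
M_\omega u=\omega u-\omega'\,(\cB w,0),
\]
where $\cB$ acts on each section.

\begin{lemma}\label{cut}
The field $M_\omega u$ is locally in $\cV$ and has zero flux, and $M_{\omega_1}M_{\omega_2}=M_{\omega_1\omega_2}$. If $\omega'$ has compact support, then $u\mapsto\omega'\cB w$ is compact for the $H^1$ norms.
\end{lemma}
\begin{proof}
The first assertions are direct computations, using $\p_z\cB w=-\cB\dv_hv$. Since $\cB$ is compact as an operator on $L^2(\Sigma)$, for every $\eta>0$ we have
\[
\|\cB\dv_hv\|_{L^2}\le\eta\|\na_hv\|_{L^2}+C_\eta\|v\|_{L^2}.
\]
Also $\|\cB w\|_{H^1(\Sigma)}\le C\|w\|_{L^2(\Sigma)}$. Rellich's theorem gives the last assertion.
\end{proof}

\subsection{Useful lemmas}
Let $K$ be a norm-continuous loop of compact operators on a complex Hilbert space $H$, with $I+K$ invertible. We define $\wind(I+K)$ as the winding number of $\det(I+\Pi K\Pi)$, where $\Pi$ is an orthogonal projection of finite rank and $\Pi K\Pi$ is uniformly close enough to $K$. This integer is independent of $\Pi$ and invariant under homotopy. A \emph{characteristic value} of a family $K(\la)$ is a point where $I+K(\la)$ is not invertible.

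\begin{lemma}[See \cite{GS,GK,BS}]\label{wind}
{\rm(a)} Let $K$ be analytic in a bounded plane domain with piecewise smooth boundary and continuous on its closure, with no characteristic value on the boundary. The winding number along the positively oriented boundary is the number of characteristic values inside, each counted with a positive multiplicity.

{\rm(b)} Let $K(k)$, $k\in\R$, be continuous, tend to $0$ at $\pm\infty$ and have no characteristic value. Then the compression of $I+K(-i\p_z)$ to $L^2((0,\infty);H)$ is Fredholm, with index $\wind(I+K)$ for increasing $k$.
\end{lemma}

Part (b) is usually stated for matrices. It extends to compact-valued $K$ because the associated Hankel operators are still compact, so invertible symbols give Fredholm operators and one may deform $K$ to $\Pi K\Pi$. As a check of the sign, the symbol $(ik-1)/(ik+1)$ has winding number and index $-1$.

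\begin{lemma}[See \cite{ADN,SS}]\label{schauder}
Let $-\Delta u+\na p=F$ and $\dv u=0$ near a boundary of class $C^{m,1/2}$. The $C^{k,1/2}\times C^{k-1,1/2}$ norm of $(u,p)$ is locally bounded in terms of $\|F\|_{C^{k-2,1/2}}$, lower order norms and the $C^{m,1/2}$ norm of the boundary. This holds for $2\le k\le m$ if $u=0$ on the boundary, and for $2\le k\le m-1$ under \eqref{BC} with $\al<\infty$.
\end{lemma}

Applying the corresponding estimates with inhomogeneous boundary data on large half-balls gives a Liouville property. A solution of the homogeneous Stokes system in a half-space is a polynomial if it has polynomial growth and polynomial boundary data. The data may be the velocity, or the normal velocity and the tangential stress. We also use that weak solutions of \eqref{NS}--\eqref{BC}, and of the adjoint linearized system, are smooth up to the wall \cite{AACG,Ga}.

\section{Construction of the right outlet}\label{S3}
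In this section functions are complex valued, and all derivatives are taken in the planar variable, which we write as $x$.

\subsection{The transfer operator}
The \emph{reference data} are a smooth function $G>0$ on $\R^2$, equal to $1$ outside a disc $B$ centred at $0$, and constants $P>\max|\Delta G|$ and $\cR\ge1$. Put
\[
\mu=\frac{P+\Delta G}{G}>0,\qquad g_0=\cR G,\qquad\text{so that}\quad -\Delta g_0+\mu g_0=\cR P .
\]
A \emph{medium} consists of a planar domain $\Omega$, a space $\cX\subset H^1(\Omega)^3$, a bilinear form $\cE$ and a bounded profile $g\ge0$. We use two kinds.
\begin{itemize}
\item A \emph{pipe section}: $\cE$ is \eqref{Esec}, $\cX$ is defined by $v\cdot n=0$ (by $u=0$ if $\al=\infty$), and $g$ is a Poiseuille profile.
\item A \emph{porous medium} with drag $\tilde\mu\ge0$: $\cX=H^1_0(\Omega)^3$ and
\[
\cE(u,\vp)=\int_\Omega\na u:\na\vp+\tilde\mu\,(2v\cdot\psi+w\vp_3).
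\]
\end{itemize}
Write $\|u\|_\cE^2=\cE(u,\bar u)$. A medium is \emph{admissible} if $\|u\|_\cE\simeq\|u\|_{H^1}$ and
\begin{equation}\label{adm}
\Big|\int_\Omega\big(v\cdot\na(g-g_0)\big)\vp_3\Big|\le\tfrac16\|u\|_\cE\|\vp\|_\cE\qquad(u,\vp\in\cX).
\end{equation}
Let $\cS=\{\la\ne0:\ 7\pi/16\le|\arg\la|\le\pi/2\}$ and $\cX_\la=\{u\in\cX:\dv v+\la w=0\}$. Given $\la\in\cS$ and $f\in L^2(B)$, we seek $u\in\cX_\la$ such that
\begin{equation}\label{pencil}
\cE(u,\vp)+\int_\Omega(\la g-\la^2)u\cdot\vp+\int_\Omega\big(v\cdot\na(g-g_0)\big)\vp_3=\int_\Omega f\vp_3\qquad\forall\vp\in\cX_{-\la}.
\end{equation}
Functions are extended by zero when necessary. Define the \emph{transfer operator} on $L^2(B)$ by
\[
T(\la)f=v\cdot\na g_0,\qquad T(0)=0 .
\]
For a pipe section, a nonzero $f$ with $f+T(\la)f=0$ corresponds to a mode $e^{\la z}u(x)$ of the equations linearized at $ge_3$.

\begin{lemma}\label{solv}
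In an admissible medium \eqref{pencil} has a unique solution, and
\begin{equation}\label{energy}
\|u\|_\cE^2+\int_\Omega(|\la|g+|\la|^2)|u|^2\le6\|f\|_{L^2}\|w\|_{L^2}.
\end{equation}
Hence $T(\la)$ is compact and $\|T(\la)\|\le C|\la|^{-2}$. For a pipe section, $T$ is analytic near $\cS\cup\{0\}$.
\end{lemma}
\begin{proof}
By conjugation we may take $\la=i|\la|e^{-i\beta}$ with $0\le\beta\le\pi/16$. The map $u\mapsto\vp=(\bar v,e^{2i\beta}\bar w)$ is an isometry of $\cX_\la$ onto $\cX_{-\la}$. For this $\vp$, the first two terms of \eqref{pencil} split into terms whose arguments lie in $[-2\beta,\pi/2+\beta]$. Multiply by $e^{-i\pi/4}$ and take real parts. Since $\cos(3\pi/8)>1/3$, \eqref{adm} gives \eqref{energy}, and the Lax--Milgram theorem applies.

For a pipe section, add the condition $\int w=0$ to the definition of $\cX_0$. Then $(v,w)\mapsto(v-\la\cB w,w)$ maps $\cX_0$ isomorphically onto $\cX_\la$. So \eqref{pencil} is a polynomial family of forms on a fixed space. It is coercive at $\la=0$, where testing with $(\bar v,0)$ gives $v=0$. Analyticity follows.
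\end{proof}

For $0<\beta<\pi/16$, let $\cC_\beta=\{|\arg\la|=\pi/2-\beta\}\cup\{0\}$, oriented upwards. Since $T$ vanishes at infinity, we regard $I+T$ on $\cC_\beta$ as a loop.

\begin{lemma}\label{crit}
Consider a sequence of admissible media and a limit medium, also admissible, all satisfying $\|u\|_{H^1}\le C\|u\|_\cE$ with one constant. Suppose that whenever $\la_n\to\la$ in $\cC_\beta$, $\la_n\neq0$ and $f_n\rightharpoonup f$, a subsequence of the solutions converges in $L^2(B)$ to some $u\in\cX_\la$. Suppose also that $u$ satisfies \eqref{pencil} in the limit medium for a dense set of test fields of the form
\[
(\psi,\la^{-1}\dv\psi)\quad\text{if }\la\ne0,\qquad(\psi,0)\text{ with }\dv\psi=0\quad\text{if }\la=0 .
\]
Then $T_n\to T$ in norm, uniformly on $\cC_\beta$. Moreover, $T$ is norm continuous on $\cC_\beta$ for every admissible medium.
\end{lemma}
\begin{proof}
For $\la=0$ the hypothesis gives $v=0$. So in all cases $T_n(\la_n)f_n\to T(\la)f$ strongly. A constant sequence of media satisfies the hypothesis, and this gives continuity. Uniform convergence follows by compactness and the bound $C|\la|^{-2}$.
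\end{proof}

The goal of this section is the following.

\begin{proposition}\label{outlet}
There are reference data, a perforated disc $\Sigma_R$, and numbers $\Phi_*,\beta,\al_1$ with the following property. For every $\al\in[\al_1,\infty]$, the section $\Sigma_R$ with the Poiseuille profile of flux $\Phi_*$ is admissible, $I+T$ is invertible on $\cC_\beta$, and $\wind_{\cC_\beta}(I+T)<0$.
\end{proposition}

\subsection{The porous plane at large Reynolds number}
Let $T_\cR$ be the transfer operator of the porous medium with $\Omega=\R^2$, $\tilde\mu=\mu$ and $g=g_0$. Put $\La=\cR\la$, $V=\cR v$, $h=\La w$, and
\[
L_j=-\Delta+j\mu+\La G-\la^2=L_j^0+m_j,\qquad m_j=j(\mu-P)+\La(G-1)\qquad(j=1,2).
\]
The operator $L^0_j$ has symbol $a_j=|\xi|^2+jP+\La-\la^2$, and $|m_j|+|\na m_j|\le C(1+|\La|)1_B$. Problem \eqref{pencil} gives
\begin{equation}\label{sys}
\dv V=-h,\qquad\curl L_2V=0,\qquad\na(L_1h-\La f)=\la^2L_2V,
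\end{equation}
and $T_\cR(\la)f=V\cdot\na G$. We write $V=V^1+V^2$, where $V^1=-\na\Delta^{-1}h$ and $V^2\in H^1$ is solenoidal. Since $L_2^0V^1$ is a gradient,
\begin{equation}\label{V2}
\langle L_2V^2,\psi\rangle=-\langle m_2V^1,\psi\rangle\qquad\text{for all solenoidal }\psi\in H^1(\R^2).
\end{equation}

The formal limit $\cR\to\infty$ is obtained by setting $\la=0$ and keeping $\La$. For $\re\La>0$ and $\la=0$, define $h=\La L_1^{-1}f$, define $V^1,V^2$ as above, and put $T_*(\La)f=V\cdot\na G$ and $T_*(0)=0$. Then \eqref{sys} still holds. The next proof shows that $V^1$ is well defined.

\begin{lemma}\label{bounds}
In both cases, with $C$ depending only on $G$ and $P$,
\begin{equation}\label{bd}
\|h\|_{L^2}+\|\hat h\|_{L^\infty}+\|V^2\|_{H^1}+\|V\|_{L^4}+\|\na V\|_{L^2}+|\la|\,\|V\|_{L^2}\le C\frac{|\La|}{1+|\La|}\|f\|_{L^2},
\end{equation}
where the last term on the left is absent if $\la=0$. In particular $T_*$ is compact-valued, analytic for $\re\La>0$ and continuous at $0$.
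\end{lemma}
\begin{proof}
Call the right side $CJ$. The bounds for $\|h\|_{L^2}$ and $|\la|\|V\|_{L^2}$ follow from \eqref{energy}. If $\la=0$, the first follows from $\|L_j^{-1}\|\le C(1+|\La|)^{-1}$, which holds in both cases. The divergence of the last equation in \eqref{sys} gives
\[
(|\xi|^2a_1-\la^2a_2)\hat h=|\xi|^2(\La\hat f-\widehat{m_1h})-i\la^2\xi\cdot\widehat{m_2V}.
\]
The terms of the symbol on the left lie in a sector of opening at most $3\pi/4$. So its modulus is at least $c(1+|\La|)(|\xi|^2+|\la|^2)$. The right side is at most $C(1+|\La|)(|\xi|^2+|\la||\xi|)J$, because $f$ and $m_j$ are supported in $B$. Hence $\|\hat h\|_{L^\infty}\le CJ$.

It follows that $\|\widehat{V^1}\|_{L^{4/3}}\le CJ$, so $\|V^1\|_{L^4}+\|\na V^1\|_{L^2}\le CJ$. Then \eqref{V2} gives $\|V^2\|_{L^2}\le CJ$. Finally $L_2\curl V=-\na^\perp m_2\cdot V$, where $\na^\perp=(-\p_2,\p_1)$. Thus $\|\curl V^2\|_{L^2}\le CJ$, and \eqref{bd} follows.
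\end{proof}

\begin{lemma}\label{limit}
{\rm(a)} As $\cR\to\infty$, $T_\cR(\La/\cR)\to T_*(\La)$ in norm, uniformly on bounded parts of $\cC_\beta$.

{\rm(b)} There is $\tau$, independent of $\cR$, such that $I+sT_\cR(\La/\cR)$ and $I+sT_*(\La)$ are invertible for all $s\in[0,1]$ and $|\La|\ge\tau$, wherever they have been defined.
\end{lemma}
\begin{proof}
(a) Let $\cR_n\to\infty$, $\La_n\to\La$ and $f_n\rightharpoonup f$. By \eqref{bd} we may assume $\La\neq0$, and that $h_n$, $V^1_n$, $V^2_n$ converge weakly and $V_n$ converges strongly in $L^2(B)$. In the limit, $L_1h-\La f$ is a constant in $H^{-2}(\R^2)$, hence zero. Also \eqref{V2} holds with $\la=0$. So $T_{\cR_n}(\La_n/\cR_n)f_n\to T_*(\La)f$ strongly, which proves (a).

(b) Otherwise there are $|\La_n|\to\infty$, $s_n\to s$ and $f_n=-s_nV_n\cdot\na G$ with $\|f_n\|_{L^2}=1$. By \eqref{bd} the $\la_n$ are bounded. Along a subsequence, $\la_n\to\la$ and $V_n\to V$ in $L^2_{\rm loc}$, with $V\ne0$, $V\in L^4$ and $\na V\in L^2$. Divide the last two equations of \eqref{sys} by $\La_n$ and pass to the limit:
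\[
\curl(GV)=0,\qquad\na q=\la^2GV,\qquad q:=Gh-f=-G^{1+s}\dv(G^{-s}V)\in L^2 .
\]
If $\la\ne0$, then $q\in H^1$ and $-\dv(G^{-1-s}\na q)=\la^2G^{-1-s}q$. Since $\la^2\notin[0,\infty)$, we get $q=0$ and $V=0$.

If $\la=0$, then $q=0$. Outside $B$ the field $V$ is harmonic and lies in $L^4$, and its flux and circulation on large circles vanish. So $V=O(|x|^{-2})$, and $GV=\na\sigma$ with $\sigma$ bounded. Multiplying $\dv(G^{-1-s}\na\sigma)=0$ by $\bar\sigma$ gives $V=0$. Both cases are contradictions.
\end{proof}

\subsection{A growing mode}
\begin{lemma}\label{mode}
For suitable $G$ and $P$, $T_*$ has a characteristic value with $|\arg\La|<\pi/3$.
\end{lemma}
\begin{proof}
\emph{Step 1. One layer.} Choose a smooth $\gamma>0$ on $\R$, equal to $1$ outside $(-1,1)$, with $\int\gamma^2(\gamma')^3\ne0$. A bump that rises steeply and falls slowly will do. For large $P$ put
\[
A_\La=-\p^2+\frac{P+\gamma''}{\gamma}+\La\gamma,\qquad\text{so that }A_0\gamma=P .
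\]
For small $|\La|$, $A_\La^{-1}$ maps $L^2(-1,1)$ to exponentially decaying functions. By contraction, the equation
\begin{equation}\label{layer}
Y'=\La A_\La^{-1}(\gamma'Y)
\end{equation}
has exactly one bounded solution with $Y(-\infty)=1$. The number $\theta(\La)=Y(+\infty)$ is analytic in $\La$. Multiply $A_0Y'=\La(\gamma'Y-\gamma Y')$ by $\gamma$ and integrate by parts:
\[
(P+\La)(\theta-1)=-\tfrac32\La\int(\gamma^2-1)Y' .
\]
Hence
\[
\theta=1+c\La^2+O(\La^3),\qquad c=-\frac3{2P}\int(\gamma^2-1)A_0^{-1}\gamma' .
\]
We have $A_0(\gamma\chi)=P\chi-\gamma^{-1}(\gamma^2\chi')'$ and $\|A_0^{-1}\|\le C/P$. Therefore
\[
A_0^{-1}\gamma'=P^{-1}\gamma\gamma'+P^{-2}(\gamma^2\gamma'')'+O_{L^2}(P^{-3}),\qquad c=-\frac9{2P^3}\int\gamma^2(\gamma')^3+O(P^{-4}).
\]
Fix $P>1+2\max|\gamma''|$ so large that $c\ne0$. As $N\to\infty$, $\theta(\zeta/\sqrt N)^N\to e^{c\zeta^2}$ locally uniformly. The limit equals $-1$ at $\zeta=e^{i\pi/4}\sqrt{\pi/|c|}$. By Hurwitz's theorem we can fix $N$ and a small $\La_0$ with
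\begin{equation}\label{root}
\theta(\La_0)^N=-1,\qquad|\arg\La_0|<\pi/3 .
\end{equation}

\emph{Step 2. $N$ concentric rings.} Let $(r,\vartheta)$ be polar coordinates. For large $\ell$ put
\[
r_j=\ell^2+j\ell,\qquad G=1+\sum_{j=1}^N\big(\gamma(r-r_j)-1\big).
\]
Then $\mu$ is bounded above and below uniformly in $\ell$. The operator $T_*$ preserves the functions $f=F(r)e^{i\vartheta}$ supported in the rings $|r-r_j|<1$. Identify $f$ with $(F_j)=(F(r_j+\cdot))\in L^2(-1,1)^N$, and let $\|F\|$ be the norm in that space. We claim that as $\ell\to\infty$ this restriction converges in norm, uniformly for $\La$ near $\La_0$, to the operator $(T_\sharp F)_j=\gamma'Y_j$. Here $h_j=\La A_\La^{-1}F_j$ and
\begin{equation}\label{sharp}
2Y_j(s)=\int_s^\infty h_j-\int_{-\infty}^sh_j+\sum_{i>j}\int_\R h_i-\sum_{i<j}\int_\R h_i .
\end{equation}

Write $h=H(r)e^{i\vartheta}$. Cut off each $h_j(r-r_j)$ smoothly within $|r-r_j|<\ell/2$ and add the results. This solves $L_1h=\La f$ up to a residual of size $O(\ell^{-2})\|F\|$ in $L^1(dr)$, supported in $|r-\ell^2|\le(N+1)\ell$. Kato's inequality gives $|L_1^{-1}q|\le(\min\mu-\Delta)^{-1}|q|$, and the latter operator has an exponentially decaying kernel. Hence
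\[
\int_0^\infty\Big|H-\sum_jh_j(r-r_j)\Big|\,dr=o(1)\|F\| .
\]
Solving $\Delta^{-1}h$ in polar coordinates, we find $|V^1|\le C\|F\|$ and
\[
V^1\cdot e_r=\frac{e^{i\vartheta}}2\Big(\int_r^\infty H(\rho)\,d\rho-\int_0^r\frac{\rho^2}{r^2}H(\rho)\,d\rho\Big).
\]
So on the $j$-th ring, $e^{-i\vartheta}V^1\cdot e_r=Y_j(r-r_j)+o(1)\|F\|$.

Next write $V^2=(b_re_r+b_\vartheta e_\vartheta)e^{i\vartheta}$. The function $m_2$ is supported in the rings, whose area is $O(\ell^2)$. So \eqref{V2} gives $\|V^2\|_{L^2}\le C\ell\|F\|$. On the interval $(\ell^2/2,2\ell^2)$ this means $\|b_r\|_{L^2(dr)}+\|b_\vartheta\|_{L^2(dr)}\le C\|F\|$. Incompressibility reads $b_r'=-(b_r+ib_\vartheta)/r$. Hence $|b_r|\le C\ell^{-1}\|F\|$ on that interval. The claim follows.

\emph{Step 3. Conclusion.} Formula \eqref{sharp} is equivalent to
\[
Y_j'=-h_j,\qquad Y_j(+\infty)=Y_{j+1}(-\infty)\ \ (j<N),\qquad Y_N(+\infty)=-Y_1(-\infty).
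\]
The equation $F+T_\sharp F=0$ says that $F_j=-\gamma'Y_j$, so each $Y_j$ solves \eqref{layer}. Thus, near $\La_0$, it has a nonzero solution exactly when $\theta(\La)^N=-1$. By \eqref{root}, $\La_0$ is an isolated characteristic value of $T_\sharp$. Lemma \ref{wind}(a), applied on a small circle about $\La_0$, shows that $T_*$ has a characteristic value inside that circle when $\ell$ is large.
\end{proof}

Fix $G$ and $P$ as in Lemma \ref{mode}. The characteristic values of $T_*$ are discrete, so we can fix $\beta\in(0,\pi/16)$ such that none lies on $\cC_\beta$.

By Lemma \ref{limit}(b), the paths $\La\mapsto I+T_\cR(\La/\cR)$ on the two tails $|\La|\ge\tau$ of $\cC_\beta$ can be deformed to straight segments joining their finite endpoints to $I$. In the same way, the path $I+T_*$ on the arc $|\La|=\tau$, $|\arg\La|\le\pi/2-\beta$, can be deformed to the two segments through $I$. By Lemma \ref{limit}(a), for large $\cR$ the operator $I+T_\cR$ is therefore invertible on $\cC_\beta$. Its winding number equals that of $I+T_*$ along the \emph{clockwise} boundary of $\{|\La|<\tau,\ |\arg\La|<\pi/2-\beta\}$. Lemmas \ref{wind}(a) and \ref{mode} give
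\begin{equation}\label{neg}
\wind_{\cC_\beta}(I+T_\cR)<0 .
\end{equation}
We fix such an $\cR$ from now on.

\subsection{From the porous plane to a perforated disc}
\begin{proof}[Proof of Proposition \ref{outlet}]
We approximate three times. Each time Lemma \ref{crit} shows that invertibility on $\cC_\beta$ and \eqref{neg} persist.

\emph{Step 1. A porous disc.} Let $\eta\in C^\infty[0,2]$ satisfy $\eta=1$ on $[0,1]$, $0<\eta\le1$ on $[0,2)$, and $\eta(s)=2-s$ near $2$. On $\Omega=\{|x|<2\varrho\}$ consider the porous medium with profile and drag
\[
g_1=g_0\,\eta(|x|/\varrho),\qquad\mu_1=(\cR P+\Delta g_1)/g_1 .
\]
For large $\varrho$ these agree with $g_0,\mu$ on $\{|x|<\varrho\}$. Moreover
\[
c\le\mu_1\le C_\varrho/\operatorname{dist}(x,\p\Omega),\qquad|\na(g_1-g_0)|\le C/\varrho,
\]
with $c,C$ independent of $\varrho$. By Hardy's inequality $\cE$ is bounded on $H^1_0(\Omega)$. So the medium is admissible, and the constant in \eqref{adm} is $O(1/\varrho)$. Lemma \ref{crit} applies as $\varrho\to\infty$, with test fields $\psi\in C_c^\infty(\R^2)$. Fix a large $\varrho$.

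\emph{Step 2. Holes.} Tile the plane by squares of side $\ve$, and let $x_j$ be the centres in $\Omega$ at distance more than $\ve$ from $\p\Omega$. Put
\[
\Gamma_j=\frac{2\pi}{\ve^2\mu_1(x_j)}\ge\frac{c_\varrho}\ve .
\]
Remove from $\Omega$ the closed discs with centres $x_j$ and radii $\frac\ve2e^{-\Gamma_j}$. Call the result $\Sigma_\ve$. Take $\al=\infty$, and let $g_\ve\in H^1_0(\Sigma_\ve)$ solve $-\Delta g_\ve=\cR P$.

For a function vanishing on the hole, the Poincar\'e inequality on the $j$-th square has squared constant $C\ve^2\Gamma_j$. Together with the Poincar\'e inequality near $\p\Omega$, this gives
\begin{equation}\label{poinc}
\|q\|_{L^2}\le C\|\na q\|_{L^2}\qquad(q\in H^1_0(\Sigma_\ve)),
\end{equation}
with $C$ independent of $\varrho$ and of small $\ve$.

Let $\chi_j$ be a smooth function of $s=\log(\ve/(2|x-x_j|))$ that equals $0$ for $s\le\frac12$, equals $s/\Gamma_j$ for $1\le s\le\Gamma_j-1$, and equals $1$ for $s\ge\Gamma_j-\frac12$. Choose its first two $s$-derivatives to be $O(1/\Gamma_j)$. For $\zeta\in C_c^\infty(\Omega)$ put $\zeta^\ve=\sum_j\zeta(x_j)\chi_j$. Only $O(\ve^{-2})$ terms occur, and for these $\Gamma_j\simeq\ve^{-2}$. Hence $\zeta^\ve\rightharpoonup0$ in $H^1$. If $q_\ve\in H^1_0(\Sigma_\ve)$ and $q_\ve\rightharpoonup q$ in $H^1_0(\Omega)$, then
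\begin{equation}\label{strange}
\int\na q_\ve\cdot\na\zeta^\ve\to-\int\mu_1q\zeta .
\end{equation}
Indeed, replacing $\chi_j$ by the truncation of $s/\Gamma_j$ to $[0,1]$ changes $\na\zeta^\ve$ by $O(\ve)$ in $L^2$. After this replacement the $j$-th term equals $-\ve^2\mu_1(x_j)\zeta(x_j)$ times the mean of $q_\ve$ on $|x-x_j|=\ve/2$. That mean differs from the mean over the square by at most $C$ times the $L^2$ norm of $\na q_\ve$ on the square. Summation gives \eqref{strange}.

Test the equation for $g_\ve$ with $\zeta(1-\sum\chi_j)$, which differs from $\zeta-\zeta^\ve$ by $O(\ve)$ in $H^1$. Every weak limit $g$ of $g_\ve$ then solves $-\Delta g+\mu_1g=\cR P$. So $g_\ve\to g_1$ in $L^4$, and
\begin{equation}\label{gerr}
\Big|\int\big(v\cdot\na(g_\ve-g_1)\big)\vp_3\Big|=\Big|\int(g_\ve-g_1)\dv(v\vp_3)\Big|\le o(1)\|u\|_{H^1}\|\vp\|_{H^1}.
\end{equation}
By \eqref{poinc}, the constant in \eqref{adm} for $\Sigma_\ve$ is $O(1/\varrho)+o(1)$. We may assume that it is less than $1/12$.

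It remains to construct test fields. By dilation and mollification, the fields $\psi\in C_c^\infty(\Omega)$ give the dense sets required in Lemma \ref{crit}. Put $d=\dv\psi$. On the $j$-th square write $\psi=\na^\perp\sigma_j+F_j$, where
\[
F_j(x)=(x-x_j)\int_0^1s\,d\big(x_j+s(x-x_j)\big)\,ds,\qquad\sigma_j(x_j)=0 .
\]
This is possible because $\dv F_j=d$. Define
\[
\psi_\ve=\psi-\sum_j\big(\na^\perp(\chi_j\sigma_j)+\chi_jF_j\big).
\]
Then $\psi_\ve\in C_c^\infty(\Sigma_\ve)$, $\psi_\ve\to\psi$ in $L^2$, and $\psi_\ve$ is solenoidal if $\psi$ is.

With $r=|x-x_j|$, each of $\chi_j$, $r\na\chi_j$, $r\Delta\chi_j$ and $\na(r\p_r\chi_j)$ has $L^2$ norm $O(1/\Gamma_j)$. Also $F_j$ is radial, and $\na\chi_j\cdot\na\sigma_j(x_j)=\curl(\chi_j\psi(x_j))$. Taylor expansion at $x_j$ therefore gives
\[
\dv\psi_\ve=d-d^\ve+O_{H^1}(\ve),\qquad\curl\psi_\ve=\curl\psi-2\curl\psi^\ve+O_{L^2}(\ve),
\]
where $d^\ve$ and $\psi^\ve$ are defined like $\zeta^\ve$.

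Let $u_\ve\rightharpoonup u$ be solutions of \eqref{pencil} with $\la_\ve\to\la$. Then $\dv v_\ve=-\la_\ve w_\ve$ converges strongly in $L^2$. Apply the identity $\int\na a:\na b=\int\curl a\curl b+\dv a\dv b$ to the pairs $(v_\ve,\psi_\ve)$ and $(v_\ve,\psi^\ve)$. With \eqref{strange} we obtain
\[
\int\na v_\ve:\na\psi_\ve\to\int\na v:\na\psi+2\mu_1v\cdot\psi,\qquad\int\na w_\ve\cdot\na\dv\psi_\ve\to\int\na w\cdot\na d+\mu_1wd .
\]
Test \eqref{pencil} with $(\psi_\ve,\la_\ve^{-1}\dv\psi_\ve)$. The other terms converge by compactness and \eqref{gerr}. So Lemma \ref{crit} applies. Fix a small $\ve$, and set $\Sigma_R=\Sigma_\ve$ and $\Phi_*=\int g_\ve$.

\emph{Step 3. Large friction.} Keep $\Sigma_R$ and $\Phi_*$ fixed and let $\al\to\infty$. The Poiseuille profiles converge to $g_\ve$ in $H^1(\Sigma_R)$. A sequence bounded in $\|\cdot\|_\cE$ has traces tending to zero. So a subsequence converges weakly in $H^1$ and strongly in $L^4$ to a field in $H^1_0$, whose Dirichlet integral is at most $\liminf\|\cdot\|_\cE^2$. It follows that the best constant in \eqref{adm} has upper limit at most $1/12$. Test fields with zero trace may be used for every $\al$, and they produce no boundary terms. So Lemma \ref{crit} applies once more.
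\end{proof}

\section{Index of the linearized problem}\label{S4}
Let $\Sigma_L$ be a disc of radius $\varrho_L$, large enough to contain $\overline{\Sigma_R}$. For $\al=\infty$ and flux $\Phi_*$ we have $|\na g^L|\le C\Phi_*\varrho_L^{-3}$. By the Poincar\'e inequality we can fix $\varrho_L$ so that
\begin{equation}\label{left}
\Big|\int_{\Sigma_L}(v\cdot\na g^L)\vp_3\Big|\le\tfrac16\|u\|_\cE\|\vp\|_\cE
\end{equation}
holds with $1/12$ in place of $1/6$. As in Step 3 above, \eqref{left} then holds for all large $\al$. Increase $\al_1$ accordingly.

Let $\cD$ be a pipe with these outlets. Assume $\al\ge\al_1$ and the curvature condition of Section \ref{S2}. Choose a smooth $\rho(z)$ that vanishes for $|z|\le Z+1$ and equals $|z|$ for large $|z|$. For $\delta>0$ put
\[
\omega=e^{\delta\rho},\qquad\cV_+=M_\omega\cV,\qquad\cV_-=M_{1/\omega}\cV,
\]
with norms $\|u/\omega\|_{H^1}$ and $\|\omega\vp\|_{H^1}$. The difference of any two solutions of Leray's problem lies in $\cV_+$. By Lemma \ref{cut}, \eqref{weak} extends to all $\vp\in\cV_-$. The linearization at a solution $U$ is the operator $\cL:\cV_+\to\cV_-'$ given by
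\[
\cL(u,\vp)=E(u,\vp)+\int_\cD(U\cdot\na u+u\cdot\na U)\cdot\vp .
\]

\begin{proposition}\label{index}
If $U$ solves Leray's problem in $\cD$ with flux $\Phi_*$, then for all small $\delta>0$ the operator $\cL$ is Fredholm with negative index.
\end{proposition}
\begin{proof}
\emph{Step 1. An invertible part.} Put $b_L=\na g^L$, $b_R=\na(g^R-g_0)$ and
\[
\cA(u,\vp)=E(u,\vp)+\sum_{i=L,R}\int_{\cD_i}\Big(\tfrac12g^i(\p_zu\cdot\vp-u\cdot\p_z\vp)+(v\cdot b_i)\vp_3\Big).
\]
By \eqref{adm} and \eqref{left}, $\cA$ is coercive on $\cV$. The form $\cA(M_\omega u,M_{1/\omega}\vp)$ differs from $\cA(u,\vp)$ by $O(\delta)\|u\|_{H^1}\|\vp\|_{H^1}$. So $\cA:\cV_+\to\cV_-'$ is invertible for small $\delta$.

Let $\mathcal Y=e^{\delta z}L^2((Z,\infty);L^2(B))$. Define $Q:\cV_+\to\mathcal Y$ and $J:\mathcal Y\to\cV_-'$ by
\[
Qu=v\cdot\na g_0,\qquad Jf(\vp)=\int_{\cD_R}f\vp_3 .
\]
Then $\cL-\cA-JQ$ is compact. Indeed, it consists of integrals over $\{z=\pm Z\}$, convective terms over $\{|z|<Z\}$, and convective terms containing $U-g^ie_3$. Each is compact when restricted to a bounded region. The tails of the last terms have small norm, by Definition \ref{def}(iii) and the Sobolev inequality on each $\Omega_\zeta$. So it suffices to study $I+\cA^{-1}JQ$. This operator is Fredholm exactly when $I+Q\cA^{-1}J$ is, and the two have the same index.

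\emph{Step 2. Comparison with the straight pipe.} Let $\cA_0$ be the analogue of $\cA$ on $\Sigma_R\times\R$, with coefficients $g^R,b_R$ and weight $e^{\delta z}$ everywhere. It is invertible for the same reason. Let $\chi(z)$ vanish for $z<Z+1$ and equal $1$ for $z>Z+2$. For $u=\cA_0^{-1}Jf$,
\[
\cA(M_\chi u,\vp)-Jf(\vp)=\cA_0(M_\chi u,\vp)-\cA_0(u,M_\chi\vp)+Jf(M_\chi\vp-\vp).
\]
After cancellation, every term on the right is supported in $Z\le z\le Z+2$. Each contains an undifferentiated $u$ or $\vp$, or one of $\chi'\cB w$ and $\chi'\cB\vp_3$, possibly differentiated. By Lemma \ref{cut}, $\cA^{-1}J-M_\chi\cA_0^{-1}J$ is compact. So is $u\mapsto Q(M_\chi u-u)$.

We may therefore replace $Q\cA^{-1}J$ by $Q\cA_0^{-1}J$. Conjugate by $e^{\delta z}$ and take the Fourier transform in $z$. The equation $\cA_0u=Jf$ becomes \eqref{pencil} with $\la=\delta+ik$. So we obtain the operator of Lemma \ref{wind}(b), with $K(k)=T(\delta+ik)$.

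\emph{Step 3. The winding number.} By Lemma \ref{solv}, $T$ is analytic with $\|T\|<1$ on some disc $|\la|\le r_0$, and it has finitely many characteristic values in $\cS$. For small $\delta$, the line $\re\la=\delta$ avoids them. Outside the disc this line lies in $\cS$, to the left of $\cC_\beta$. Lemma \ref{wind}(a), applied between the two contours, gives
\[
\wind_{\re\la=\delta}(I+T)\le\wind_{\cC_\beta}(I+T)<0 .
\]
Lemma \ref{wind}(b) completes the proof.
\end{proof}

\section{Non-existence}\label{S5}
Take $\Sigma_L,\Sigma_R,\Phi_*$ as above. Choose $\al_*\ge\al_1$ so that the curvature condition holds for all $\cD_t$, $t\in X_1$. Fix $\al\in[\al_*,\infty]$, and let $S_t$ be the graph of $t$ over $D$.

\subsection{Variation of the wall}
Map $\cD_0$ onto $\cD_t$ by $(x',y)\mapsto(x',y+t(x')\chi(y))$, with a fixed cut-off $\chi$ equal to $1$ near $0$. Transport fields by the Piola transform. It preserves incompressibility, tangency, the no-slip condition and the flux. Thus \eqref{weak} becomes an equation $\cF(t,U)=0$ in $\cV_-'$, posed on fixed spaces. The dependence on $t$ is confined to a bounded region and is smooth for the $C^2$ norm.

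Let $U$ be a solution in $\cD_t$, and let $\vp\in\cV_-$ annihilate the range of $\cL$. Then $\vp$ is smooth, satisfies \eqref{BC}, and solves
\begin{equation}\label{adj}
-\Delta\vp-U\cdot\na\vp+\sum_j\vp_j\na U_j+\na\pi=0,\qquad\dv\vp=0
\end{equation}
for some pressure $\pi$.

\begin{lemma}\label{hadamard}
If $\vp$ also annihilates the range of $\p_t\cF(t,U)$, then $\cG=0$ on $S_t$. Here $\cG=-\p_nU\cdot\p_n\vp$ if $\al=\infty$. If $\al<\infty$,
\[
\cG=2\bS U:\bS\vp+(U\cdot\na U)\cdot\vp+\al(\p_n+\dv_Sn)(U\cdot\vp)-\vp\cdot\na_S\sigma-U\cdot\na_S\sigma^*,
\]
where $\sigma=2n\cdot\bS U\,n-p$ and $\sigma^*=2n\cdot\bS\vp\,n-\pi$, and $\na_S,\dv_S$ are surface derivatives.
\end{lemma}
\begin{proof}
Let $\mathsf Y$ be the velocity field of a variation of the domain, and put $\nu=\mathsf Y\cdot n$. Every $\nu\in C_c^\infty(S_t)$ occurs. The transported fields have Eulerian derivatives $\dot U=\curl(\mathsf Y\times U)$ and $\dot\vp=\curl(\mathsf Y\times\vp)$.

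Let $\al<\infty$. Moving the domains of integration in \eqref{weak} contributes the integral of $\nu$ times the first three terms of $\cG$. By Green's formula and the equations, the variations of the fields contribute $\int_{S_t}(\sigma\dot\vp\cdot n+\sigma^*\dot U\cdot n)$. Now use $\dot\vp\cdot n=\dv_S(\nu\vp)$ and $\dot U\cdot n=\dv_S(\nu U)$, and integrate by parts. The total is $\int_{S_t}\nu\cG$.

Let $\al=\infty$. Then $\dot\vp=-\nu\p_n\vp$ and $\dot U=-\nu\p_nU$ on the wall. The motion of the domain contributes $\int\nu\,\p_nU\cdot\p_n\vp$, and each field contributes the negative of this. The total is again $\int_{S_t}\nu\cG$.
\end{proof}

\subsection{Generic walls}
\begin{proposition}\label{walls}
There is a residual set $X_0\subset X_1$ with the following property. Let $t\in X_0$, and let $U\not\equiv0$ and $\vp\not\equiv0$ be smooth solutions of \eqref{NS} and \eqref{adj} in $\cD_t$ satisfying \eqref{BC}. Then $\cG\not\equiv0$ on $S_t$.
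\end{proposition}
\begin{proof}
\emph{Step 1. Two alternatives.} On the wall, define tangent vectors $a,b$ and a quadratic form in the tangent vector $\xi$ by
\begin{align*}
(a,b)&=(\p_nU,\p_n\vp),&\mathsf Q(\xi)&=|\xi|^2a\cdot b+(a\cdot\xi)(b\cdot\xi)&&\text{if }\al=\infty,\\
(a,b)&=(U,\vp),&\mathsf Q(\xi)&=(a\cdot\xi)(b\cdot\xi)&&\text{if }\al<\infty .
\end{align*}
In both cases $\mathsf Q\equiv0$ forces $a=0$ or $b=0$. In the first case this is seen by taking the trace.

Suppose $\cG\equiv0$. If $\mathsf Q\equiv0$ at all points of $S_t$, then $a$ or $b$ vanishes on an open piece of $S_t$. By \eqref{BC} and incompressibility, the corresponding field $W\in\{U,\vp\}$ satisfies $W=0$ and $\na W=0$ on that piece.

We claim that $\na^2W$ does not vanish identically there. The pair $\mathbf W=(W,\curl W)$ locally satisfies $|\Delta\mathbf W|\le C(|\mathbf W|+|\na\mathbf W|)$, as one sees by taking the curl of the equation. If $\na^2W$ vanished on the piece, $\mathbf W$ would have zero Cauchy data. Unique continuation \cite{Ar} would give $W\equiv0$. This proves the claim.

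Consequently $t$ belongs to one of countably many sets $\cN(x_0,e,j)$, where $x_0\in D\cap\mathbb Q^2$, $e\in\mathbb Q^2\setminus\{0\}$ and $j\in\mathbb N$. By definition, $t\in\cN(x_0,e,j)$ if there are smooth solutions $(U,p,\vp,\pi)$ of \eqref{NS}, \eqref{adj} and \eqref{BC} in the part of $\cD_t$ within distance $1/j$ of $O_t=(x_0,t(x_0))$, with $C^2$ norm at most $j$, such that one of the following holds:
\begin{itemize}
\item[(A)] $\cG=0$ on this part of the wall, and $|\mathsf Q(e_{\tan})|\ge1/j$ at $O_t$, where $e_{\tan}$ is the tangential part of $(e,0)$;
\item[(B)] some $W\in\{U,\vp\}$ satisfies $W=0$ and $\na W=0$ on this part of the wall, and $|\na^2W(O_t)|\ge1/j$.
\end{itemize}
It suffices to prove that each $\cN=\cN(x_0,e,j)$ is nowhere dense.

\emph{Step 2. Oscillating walls.} Suppose that $\overline\cN$ has an interior point $t$. It then contains a $C^m$-ball of $X$ about $t$, for some $m\ge5$. Take new Cartesian coordinates $(x',y)$ centred at $O_t$, in which $\cD_t$ is locally $\{y>\mathsf h(x')\}$ with $\na\mathsf h(0)=0$. Let $\xi=e_{\tan}/|e_{\tan}|$.

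Add $k^{-m-1/2}\cos(k\xi\cdot x')$ to $\mathsf h$, cut off outside a fixed small neighbourhood of $0$. As $k\to\infty$ these walls converge in $C^m$, so they eventually belong to $\overline\cN$. Hence there are elements of $\cN$ whose walls near $0$ are
\[
\mathsf h_k=\mathsf h+k^{-m-1/2}\cos(k\xi\cdot x')+O_{C^{m+1}}(k^{-m-1}).
\]
The $\mathsf h_k$ are bounded in $C^{m,1/2}$. Let $(U_k,p_k,\vp_k,\pi_k)$ be the associated solutions. We may assume that the same alternative holds for all $k$. Lemma \ref{schauder} and a bootstrap bound $U_k,\vp_k$ in $C^{m,1/2}$ near $0$ if $\al=\infty$, and in $C^{m-1,1/2}$ if $\al<\infty$. The pressures have one derivative less. Passing to subsequences, we write $U(0)$, $a$, $b$ and so on for limits at the origin. The lower bound in (A) or (B) holds for these limits.

Translate vertically so that $\mathsf h_k(0)=0$. For a sequence $A_k$ bounded in $C^{q,1/2}$, $q\ge1$, let $\mathsf T_qA_k$ be its Taylor polynomial of degree $q$ at $0$. Along a subsequence, define
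\[
[A]_q(x)=\lim_{k\to\infty}k^{q+1/2}(A_k-\mathsf T_qA_k)(x/k).
\]
The limit exists in $C^q_{\rm loc}$ and has polynomial growth. Taylor's formula gives the following rules.
\begin{itemize}
\item $[\p A]_{q-1}=\p[A]_q$, and $[A]_q=0$ if $A_k$ is bounded in $C^{q+1}$.
\item For smooth $\Psi$, $[\Psi(A)]_q=\Psi'(A(0))[A]_q$.
\item For $q\le m$, $[A(x',\mathsf h(x'))]_q=[A]_q(x',0)+\p_yA(0)[\mathsf h]_q$.
\end{itemize}
Here $[\mathsf h]$ refers to the sequence $\mathsf h_k$. Writing $\doteq$ for equality modulo polynomials, we have $[\mathsf h]_m\doteq\cos(\xi\cdot x')$, and $[\mathsf h]_q=0$ for $q<m$.

\emph{Step 3. Alternative} (A). The convective terms are one derivative smoother than $\Delta U_k$ and $\Delta\vp_k$. So the top-order limits of $U_k$ and $\vp_k$ solve the homogeneous Stokes system in $\{y>0\}$. The decaying Stokes solution with boundary value $(A',A_y)e^{i\xi\cdot x'}$ has velocity and pressure
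\begin{equation}\label{half}
\Big((A',A_y)+(i\xi\cdot A'-A_y)\,y\,(i\xi,-1)\Big)e^{i\xi\cdot x'-y},\qquad2(A_y-i\xi\cdot A')e^{i\xi\cdot x'-y}.
\end{equation}
By the Liouville property after Lemma \ref{schauder}, each limit below equals the real part of such a solution, modulo polynomials.

Let $\al=\infty$. At the origin $\p_y=-\p_n$. The no-slip condition gives $[U]_m\doteq a\cos(\xi\cdot x')$ on $y=0$. By \eqref{half}, the tangential part of $-\p_y[U]_m$ there is $(a+(a\cdot\xi)\xi)\cos(\xi\cdot x')$, modulo polynomials. The same holds for $\vp$, with $b$ in place of $a$. Since $\cG=-\na U:\na\vp$ on the wall,
\[
0=[\cG]_{m-1}\doteq-2\mathsf Q(\xi)\cos(\xi\cdot x').
\]

Let $\al<\infty$. The condition $U\cdot n=0$ gives $[U_y]_{m-1}\doteq a\cdot\na\cos(\xi\cdot x')$ on $y=0$. The friction condition, at order $m-2$, says that $[U]_{m-1}$ has zero tangential stress. These data are attained by \eqref{half} with $A'=0$ and $A_y=i\xi\cdot a$. Hence
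\[
[\sigma]_{m-2}\doteq-2a\cdot\na\cos(\xi\cdot x'),\qquad[\sigma^*]_{m-2}\doteq-2b\cdot\na\cos(\xi\cdot x').
\]
The first three terms of $\cG$ are bounded in $C^{m-2}$. Therefore
\[
0=[\cG]_{m-3}\doteq-4\mathsf Q(\xi)\cos(\xi\cdot x').
\]
In both cases $\mathsf Q(\xi)=0$, contrary to (A).

\emph{Step 4. Alternative} (B). After a gradient is absorbed in the pressure, $W_k$ solves the Stokes system with force $F_k=-U_k\cdot\na U_k$ or $F_k=2(\bS\vp_k)U_k$. In both cases $F_k$ is bilinear in $(U_k,\na W_k)$. Since $W_k$ vanishes on the wall, it is bounded in $C^{m,1/2}$. So $F_k$ is bounded in $C^{m-1,1/2}$. Each $\p_iW_k$ also vanishes on the wall. Lemma \ref{schauder}, applied to $\p_iW_k$, shows that $W_k$ is bounded in $C^{m+1,1/2}$.

Since $\na W(0)=0$, we get $[F]_{m-1}=0$. So $\widetilde W=[W]_{m+1}$ solves the homogeneous Stokes system. The condition $\na W_k=0$ on the wall gives
\[
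\p_i\widetilde W\doteq-\p_y\p_iW(0)\cos(\xi\cdot x')\qquad\text{on }y=0 .
\]
It also shows that $\p_y^2W(0)$ is the only second derivative of $W$ that can be nonzero at the origin. Taking $i$ tangential, we see that $\widetilde W$ is a polynomial on $y=0$. By the Liouville property it is a polynomial everywhere. Taking the normal derivative, we then find $\p_y^2W(0)=0$, contrary to (B).
\end{proof}

\subsection{End of proof}
\begin{proof}[Proof of Theorem \ref{generic}]
Let $\mathcal Z$ be the set of pairs $(t,U)$ with $t\in X_1$ such that $U$ is the pull-back of a solution in $\cD_t$ with flux $\Phi_*$. Give it the topology of $X$ in $t$, and that of the norm $\sup_\zeta\|\cdot\|_{H^1(\Omega_\zeta)}$ in $U$. By Definition \ref{def}(iii), $\mathcal Z$ is a separable metric space. It therefore suffices to show that each $(t_0,U_0)\in\mathcal Z$ with $t_0\in X_0$ has a neighbourhood in $\mathcal Z$ whose projection to $X_1$ is nowhere dense.

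By Proposition \ref{index}, the linearization $\cL$ at $(t_0,U_0)$ is Fredholm with negative index. By Lemma \ref{hadamard} and Proposition \ref{walls}, the ranges of $\cL$ and $\p_t\cF$ together span $\cV_-'$. Choose a finite-dimensional $\Theta\subset X$ such that
\[
\Theta\times\cV_+\ni(s,u)\longmapsto\p_t\cF\,s+\cL u\in\cV_-'
\]
is onto. Its kernel has dimension $d=\dim\Theta+\operatorname{ind}\cL<\dim\Theta$. Let $\Pi:\Theta\times\cV_+\to\R^d$ be bounded, linear and injective on this kernel. Write $t=t_0+s+t'$, where $s\in\Theta$ is the image of $t-t_0$ under a $C^2$-continuous projection onto $\Theta$.

Take two points $(t_1,U_1),(t_2,U_2)$ of $\mathcal Z$ near $(t_0,U_0)$, and subtract their equations. The Sobolev inequality on each $\Omega_\zeta$ gives
\[
\|\p_t\cF(t_1-t_2)+\cL(U_1-U_2)\|_{\cV_-'}\le\eta\big(\|t_1-t_2\|_{C^2}+\|U_1-U_2\|_{\cV_+}\big),
\]
where $\eta$ tends to $0$ as the neighbourhood shrinks. Put $c_i=\Pi(s_i,U_i-U_0)$. For small $\eta$ we obtain
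\[
|s_1-s_2|+\|U_1-U_2\|_{\cV_+}\le C\big(|c_1-c_2|+\|t_1'-t_2'\|_{C^2}\big).
\]
So on this neighbourhood $s$ is a Lipschitz function of $(c,t')$, and $c$ ranges over a bounded subset of $\R^d$. The function extends to the closure of its domain. Hence the closure of the projection meets each slice $t_0+t'+\Theta$ in a Lipschitz image of a subset of $\R^d$. Since $d<\dim\Theta$, that image is a null set in the slice. The projection is therefore nowhere dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Join $\Sigma_L$ to the outer disc of $\Sigma_R$ by a smooth contraction with a flat annular shoulder. Close the rods formed by the holes of $\Sigma_R$ with smooth caps. The resulting pipe $\cD_0$ contains a straight pipe, and so do its deformations $\cD_t$ on the shoulder. Put $C_0=\al_*\Phi_*$.

Given $\al\Phi\ge C_0$, let $L=\Phi/\Phi_*$, so that $L\al\ge\al_*$. By Theorem \ref{generic} and Baire's theorem, some $\cD_t$ has no solution with friction $L\al$ and flux $\Phi_*$. If $u$ solved the problem in $L\cD_t$ with friction $\al$ and flux $\Phi$, then $Lu(L\,\cdot)$ would be such a solution. So $\cD=L\cD_t$ has the required property.
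\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By scaling, assume $\Phi=\Phi_*$. Take a pipe from Theorem \ref{generic} in which there is no solution for $\al=\infty$. By \cite{LS}, there is a field $U$ satisfying Definition \ref{def}(i)--(ii) with $\sup_\zeta\|U\|_{H^1(\Omega_\zeta)}<\infty$. By local regularity all its derivatives are bounded. So every sequence of its translates towards $z=\pm\infty$ has a subsequence converging locally smoothly to a bounded solution of flux $\Phi_*$ in $\Sigma_R\times\R$ or $\Sigma_L\times\R$.

Let $g^Le_3+u$ be such a limit in $\Sigma_L\times\R$. Test its equation with $M_{\omega^{-2}}u$. By \eqref{left}, for small $\delta$ the linear terms are at least $c\|u/\omega\|_{H^1}^2$. After an integration by parts, the quadratic term is at most $C\delta\|u\|_{L^\infty}\|u/\omega\|_{H^1}^2$ in modulus. Taking $\delta$ small gives $u=0$.

If every limit in $\Sigma_R\times\R$ were also the Poiseuille flow, then $U$ would satisfy Definition \ref{def}(iii). This is impossible, so $\Sigma=\Sigma_R$ has the required property.
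\end{proof}

\end{document}
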